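\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}\z@{0.3em}{-.5em}{$\bullet$ \ \normalfont\itshape}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\rd}{\,\mathrm{d}}
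\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[Charge-transfer splitting]{Asymptotics of the charge-transfer splitting in many-electron molecular ions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Coulomb Hamiltonian of $2N-1$ electrons and two identical nuclei at a large distance $R$. Its lowest levels come in even and odd pairs, split by the tunneling of one electron. The asymptotics of this splitting is a theorem for the one-electron ion $\mathrm{H}_2^+$, while for heavier atoms it has been a formal computation going back to Firsov, Herring and Smirnov. In this article we prove their formula, with the exact power of $R$ and the exact constant, for every $N$ and with the Pauli principle. We assume only that the molecule dissociates into fragments with $N$ and $N-1$ electrons. The constant is expressed through the tail of the atomic ground state. For $S$ states we deduce the double exchange law of Anderson and Hasegawa. We also check the assumption, and prove that the constant is not zero, for $\mathrm{He}_2^+$, for all helium-like ions and for lithium-like ions of large charge.
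\end{abstract}

\maketitle
\tableofcontents

\noindent{\bf AMS 2020 Mathematics Subject Classification:} 81V55, 81U26, 35J10.\\
\noindent{\bf Keywords:} Many-electron Schr\"odinger operators, double wells, resonant charge exchange.

\section{Introduction}

A homonuclear molecular ion is made of two identical nuclei, a distance $R$ apart, and an odd number $2N-1$ of electrons. For large $R$ it looks like an atom with $N$ electrons next to an ion with $N-1$ electrons, and the atom may be on either side. Tunneling between these two arrangements splits each energy curve into an even and an odd one. This \emph{charge-transfer splitting} governs resonant charge exchange in slow collisions, and hence the mobility of ions in their parent gas, see \cite{BHJS,Sm}. The mathematical situation depends on whether the tunneling electron is alone.

When $N=1$ the system is $\mathrm{H}_2^+$, and the splitting is asymptotic to $4Re^{-R-1}$. This value, found by Herring \cite{He}, has long been a theorem: see \cite{Ha}, and \cite{GGHS} for the complete expansion. One-particle double wells continue to be studied, for instance in \cite{GJ,FSW}.

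When $N\geq2$, the physics literature \cite{Fi,He,BHJS,Sm} predicts that the splitting for a neutral atom and its ion is
\begin{equation}\label{E:formal}
A^2R^{2/\kappa-1}e^{-\kappa R-1/\kappa},
\end{equation}
times a factor depending on spins and angular momenta. Here $\kappa^2/2$ is the ionization energy of the atom and $A$ is the amplitude of the tail of its ground state. The derivation freezes the two ionic cores and applies the WKB method to the remaining electron. On the rigorous side, Morgan and Simon \cite{MS} proved that the energy curves of any molecule have expansions in powers of $1/R$, but these expansions do not see the splitting. Decay estimates such as those of \cite{Ag} bound it from above by an exponential. We know of no proof of \eqref{E:formal} for an atom with more than one electron. This article provides one.

There are three obstacles. The variables do not separate. Fermionic ground states change sign, so that the maximum principle is not available. Finally, no small parameter freezes the cores: an error of fixed size in their energy, however small, changes the exponential rate in \eqref{E:formal}.

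We follow the scheme by which Hislop, Popoff and Soccorsi \cite{HPS}, building on \cite{BH}, computed the exponentially small distance from the band functions of a half-plane magnetic Laplacian to the Landau levels. One corrects the exact state of a single well in the barrier, cuts it off well past the interface, and shows that it is close to a true eigenfunction in a Sobolev norm. The shift of the energy is then a boundary term, up to the square of the residual. To carry this out for many electrons, we measure the progress of the tunneling by the \emph{median} of the distances from the electrons to one nucleus. An exponential weight built on the median acts on one electron at a time and leaves the cores untouched. It yields estimates which lose only an arbitrarily small power of $R$, and which do not use positivity.

\subsection{The molecular Hamiltonian}

\paragraph{The atom and its ions}
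Put $\cH_k:=\bigwedge^kL^2(\R^3;\C^2)$. In atomic units, the Hamiltonian of $k$ electrons and one nucleus of charge $Z$ is
$$
h_k:=\sum_{i=1}^k\Big(-\frac12\Delta_i-\frac{Z}{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}\quad\text{on }\cH_k .
$$
Let $E_k$ be the bottom of its spectrum, with $E_0:=0$. By the HVZ theorem the essential spectrum of $h_k$ starts at $E_{k-1}$, so $E_k\leq E_{k-1}$. By Zhislin's theorem the inequality is strict if $k<Z+1$ (see \cite{CFKS,Zh}). We fix $N\geq2$ and $Z>N-1$. Then $E_N<E_{N-1}<E_{N-2}$, and the ground spaces $\cG_k:=\ker(h_k-E_k)$, $k=N-1,N$, are non-trivial and of finite dimension. We call the system with $N$ electrons the atom, and the one with $N-1$ electrons the ion. Set
$$
Q:=Z-N+1,\qquad \kappa:=\sqrt{2(E_{N-1}-E_N)},\qquad \nu:=Q/\kappa .
$$
Thus $Q$ is the charge of the ion, and $Q=1$ when the atom is neutral.

\paragraph{The molecule}
Let $e$ be a unit vector and $n:=2N-1$. The operator under study is
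$$
H:=\sum_{i=1}^n\Big(-\frac12\Delta_i-\frac{Z}{|x_i|}-\frac{Z}{|x_i-Re|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}+\frac{Z^2}R\quad\text{on }\cH_n .
$$
Put $E_\infty:=E_N+E_{N-1}$. Our only assumption is that no other sharing of the electrons has as low an energy:
\begin{equation}\label{H}
E_k+E_{n-k}>E_\infty,\qquad N<k\leq n .
\end{equation}
It follows from strict convexity of $k\mapsto E_k$ in the bound range, which agrees with the measured ionization energies and electron affinities. A condition of the same kind is used in the theory of van der Waals forces \cite{AnSi}. Since $E_k$ is non-increasing, \eqref{H} implies
\begin{equation}\label{H2}
E_k+E_l>E_\infty\quad\text{whenever } k+l\leq n \text{ and } \{k,l\}\neq\{N,N-1\}.
\end{equation}

\subsection{Even versus odd}

\paragraph{Symmetries}
The operator $H$ commutes with the inversion $\cI$, which replaces each $x_i$ by $Re-x_i$ and does not act on spins. It also commutes with the group $\sG:=O(2)\times SU(2)$, formed by the orthogonal maps fixing $e$ and by the spin rotations. This group acts as well on
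$$\cG:=\cG_N\otimes\cG_{N-1}.$$
For an irreducible representation $\Gamma$ of $\sG$, we write $\cG^\Gamma$ and $\cH^\Gamma$ for the isotypic components of $\cG$ and $\cH_n$, and $\cH^{\Gamma,\pm}$ for the part of $\cH^\Gamma$ where $\cI=\pm1$.

\paragraph{Dyson orbitals}
We view $\Phi\in\cG_N$ as a function of the last position $x$, with values in $\cH_{N-1}\otimes\C^2$. Let $P$ be the orthogonal projection of $\cH_{N-1}$ onto $\cG_{N-1}$. The \emph{Dyson orbital} of $\Phi$ is
$$
d_\Phi(x):=\sqrt N\,P\Phi(\cdot,x)\in\cG_{N-1}\otimes\C^2 .
$$
It plays the role of the wave function of the outer electron.

\paragraph{Main goal}
We want to compute the difference between the odd and the even levels in each sector $\Gamma$, in terms of the behavior of $d_\Phi$ at infinity. That behavior is predicted in \cite{KD}. Upper bounds with the right power are proved in \cite{AHHM}, together with lower bounds for two electrons. Related results on the two-cluster region are in \cite{LS,CHH}. We need a version with a remainder, valid for all fermionic atoms, and we start with it.

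\subsection{Main results and outline}

\begin{theorem}\label{T:dyson}
There are linear maps $a(\omega):\cG_N\to\cG_{N-1}\otimes\C^2$, smooth in $\omega\in\mathbb S^2$, such that for every $\Phi\in\cG_N$ and $\epsilon>0$,
$$
d_\Phi(r\omega)=r^{\nu-1}e^{-\kappa r}\big(a(\omega)\Phi+\cO(r^{-1+\epsilon})\big),\qquad r\to+\infty,
$$
uniformly in $\omega$.
\end{theorem}

Put $\cA(\omega):=a(\omega)\otimes1$, which maps $\cG$ to $\cG_{N-1}\otimes\C^2\otimes\cG_{N-1}$. Let $\sX$ exchange the two outer factors of the latter space. We define a self-adjoint operator on $\cG$, commuting with $\sG$, and a scale:
$$
K:=(-1)^{N-1}\cA(e)^*\,\sX\,\cA(e),\qquad \cT(R):=R^{2\nu-1}e^{-\kappa R-\nu}.
$$
The central result is the following.

\begin{theorem}\label{T:main}
Assume \eqref{H}. There is $c_0>0$ such that the following holds for large $R$ and every $\Gamma$. The spectrum of $H$ in $\cH^{\Gamma,\pm}$ below $E_\infty+c_0$ consists of exactly $m:=\dim\cG^\Gamma$ eigenvalues $\lambda_1^\pm,\dots,\lambda_m^\pm$, counted with multiplicity. They are all equal to $E_\infty+Q(Q-1)/R+\cO(R^{-2})$, and for every $\epsilon>0$,
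\begin{equation}\label{E:main}
\sum_{k=1}^m(\lambda_k^--\lambda_k^+)=4\pi\,\cT(R)\Big(\tr\big(K|_{\cG^\Gamma}\big)+\cO(R^{-1/2+\epsilon})\Big).
\end{equation}
\end{theorem}

\begin{remark}\label{R:irred}
If $\Gamma$ occurs once in $\cG$, then by Schur's lemma $\lambda_k^\pm=\lambda^\pm$ does not depend on $k$, and $K$ is a number $K_\Gamma$ on $\cG^\Gamma$. In that case \eqref{E:main} gives the individual splitting, $\lambda^--\lambda^+=4\pi\cT(R)(K_\Gamma+\cO(R^{-1/2+\epsilon}))$. For hydrogen one would have $\kappa=\nu=1$ and $K=1/\pi$, which gives back $4Re^{-R-1}$.
\end{remark}

Next we make $K$ explicit. We speak of \emph{$S$ states} when the elements of $\cG_{N-1}$ and $\cG_N$ are invariant under space rotations, and these spaces are single spin multiplets, of spins $s$ and $s\pm\frac12$ respectively. Then $a$ does not depend on $\omega$, and $4\pi\,a^*a=A^2$ for a number $A\geq0$.

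\begin{theorem}\label{T:spin}
Assume \eqref{H}, and that the ion and the atom have $S$ states of spins $s$ and $s\pm\frac12$. For each total spin $S=\frac12,\frac32,\dots,2s\pm\frac12$ and for large $R$, the operator $H$ has one even level $\lambda_S^{\rm g}$ and one odd level $\lambda_S^{\rm u}$ of spin $S$ below $E_\infty+c_0$. For every $\epsilon>0$,
\begin{equation}\label{E:spin}
\lambda_S^{\rm u}-\lambda_S^{\rm g}=\cT(R)\Big(\pm(-1)^{S-\frac12}\,\frac{S+\frac12}{2s+1}\,A^2+\cO(R^{-1/2+\epsilon})\Big).
\end{equation}
\end{theorem}

Finally, we give cases where nothing is left to assume.

\begin{theorem}\label{T:examples}
The assumptions of Theorem \ref{T:spin} hold, and $A>0$, in the two following cases:
\begin{enumerate}[i)]
\item $N=2$ and $Z\geq2$;
\item $N=3$ and $Z$ large enough.
\end{enumerate}
In particular the ground level of $\mathrm{He}_2^+$ is odd for large $R$, and
$$
\lambda_{1/2}^{\rm g}-\lambda_{1/2}^{\rm u}=\tfrac12A^2R^{2/\kappa-1}e^{-\kappa R-1/\kappa}\big(1+\cO(R^{-1/2+\epsilon})\big).
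$$
\end{theorem}

Section \ref{S:atom} deals with the atom and proves Theorem \ref{T:dyson}. In Section \ref{S:well} we build the quasi-modes and compare them with eigenfunctions. Theorem \ref{T:main} is proved in Section \ref{S:split}, and Theorems \ref{T:spin} and \ref{T:examples} in Section \ref{S:spin}.

\subsection{Influence of the atomic structure}

The cores enter the leading term only through $\kappa$, $Q$ and $a(e)$. For a closed-shell ion, $s=0$, and \eqref{E:spin} is the prediction \eqref{E:formal} for alkali dimer ions. For $s\geq1$ several values of $S$ occur, and the splitting is proportional to $S+\frac12$. This is the double exchange law, which Anderson and Hasegawa \cite{AH} obtained in a model with a postulated hopping term. Here both the law and the hopping amplitude come from the Coulomb Hamiltonian.

We point out two limitations. We do not prove \eqref{H} for all atoms. Nor do we prove that the amplitude is non-zero beyond Theorem \ref{T:examples}; this is a question about a single atom. If the coefficient vanishes in some sector, then \eqref{E:main} remains true there, but it is only an upper bound.

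\section{Asymptotics of the atomic ground states}\label{S:atom}

The proof of Theorem \ref{T:dyson} has three steps. We bound the energy from below when an electron is far out. We deduce weighted estimates with an almost optimal power. We then reduce the problem to a radial equation. Assumption \eqref{H} is not used in this section.

Unlabelled norms are $L^2$ norms, scalar products are antilinear in the first entry, and $\la v,\sH v\ra$ is understood as a quadratic form on $H^1$. The letters $C,c$ denote positive constants independent of $R$.

\subsection{Getting started: localization and the $N$-th electron}

Let $\sH$ be any of the Schr\"odinger operators of this article, acting on functions with or without symmetry. Hardy's inequality gives $\la v,\sH v\ra\geq\frac14\|\nabla v\|^2-C\|v\|^2$. We use two classical identities \cite{Ag,CFKS}. For real Lipschitz functions with $\sum J_\alpha^2=1$, the IMS formula is
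$$
\la v,\sH v\ra=\sum_\alpha\la J_\alpha v,\sH J_\alpha v\ra-\frac12\sum_\alpha\big\||\nabla J_\alpha|v\big\|^2 .
$$
For $v\in H^2$, $\mu\in\R$ and a real bounded Lipschitz function $F$, Agmon's identity is
\begin{equation}\label{E:agmon}
\big\la e^Fv,(\sH-\mu-\tfrac12|\nabla F|^2)e^Fv\big\ra=\operatorname{Re}\big\la e^Fv,e^F(\sH-\mu)v\big\ra .
\end{equation}
It implies, with $C$ depending on $F$ and $\mu$ only through bounds on $\nabla F$ and $\mu$,
\begin{equation}\label{E:grad}
\|e^F\nabla v\|\leq C\big(\|e^Fv\|+\|e^F(\sH-\mu)v\|\big).
\end{equation}
A weight $F$ which is not bounded above is handled by using $\min(F,T)$ and letting $T\to\infty$. We fix smooth functions $\chi,\tilde\chi\geq0$ on $\R_+$ with $\chi^2+\tilde\chi^2=1$, $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

For a configuration of at least $N$ electrons, define
$$
t:=\text{the $N$-th smallest of the $|x_i|$},\qquad \tau:=\text{the $(N-1)$-th smallest of the $|x_i|$}.
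$$
For the atom, $t$ is the largest distance to the nucleus. For the molecule, it is the median. Both functions are symmetric and Lipschitz, and almost everywhere $|\nabla t|=|\nabla\tau|=1$ and $\nabla t\cdot\nabla\tau=0$.

\begin{lemma}\label{L:ext}
Let $\epsilon>0$. The following bounds hold for $v\in H^1$, if $L$ is large enough.
\begin{enumerate}[i)]
\item If $v\in\cH_N$ is supported in $\{t\geq L\}$, then
$$\la v,h_Nv\ra\geq\int\Big(E_{N-1}-\frac{Q+\epsilon}t\Big)|v|^2 .$$
\item If $v\in\cH_N$ is supported in $\{\tau\geq L\}$, then $\la v,h_Nv\ra\geq(E_{N-2}-\epsilon)\|v\|^2$.
\item If $v\in\cH_n$ is supported in $\{L\leq t\leq0.8R\}$, then
$$\la v,Hv\ra\geq\int\Big(2E_{N-1}-\frac{Q+\epsilon}t-\frac CR\Big)|v|^2 .$$
\end{enumerate}
\end{lemma}

\begin{proof}
i) Let $0<\eta<\min(\frac1{20},\frac{\epsilon}{4N})$. For a set $Y$ of electrons put
$$
J_Y:=\prod_{i\in Y}\chi\Big(\frac{|x_i|}{\eta t}\Big)\prod_{i\notin Y}\tilde\chi\Big(\frac{|x_i|}{\eta t}\Big).
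$$
The localization error is at most $C/t^2$. Since $2\eta t<t$, only sets with $|Y|\leq N-1$ contribute. The function $J_Yv$ is antisymmetric in the variables of $Y$, so these electrons have energy at least $E_{|Y|}$. We drop the kinetic energy of the others. If $|Y|\leq N-2$, we get the lower bound $E_{N-2}-C/t$, which exceeds $E_{N-1}$ for large $L$. If $|Y|=N-1$, the remaining electron is at distance exactly $t$ from the nucleus. Its potential energy is at least
$$
-\frac Zt+\frac{N-1}{(1+2\eta)t}\geq-\frac{Q+\epsilon/2}t .
$$

ii) Use the same partition with $L/3$ in place of $\eta t$. Then $|Y|\leq N-2$, and all the errors are $\cO(1/L)$.

iii) Give each electron one of three factors: $\chi(|x_i|/\eta t)$, or $\chi(20|x_i-Re|/R)$, or the product of the two corresponding $\tilde\chi$. The first two have disjoint supports, so the squares add up to one. Let $Y$ and $Y'$ be the sets of electrons of the first and second kind. As before $|Y|\leq N-1$. Moreover $|Y'|\leq N-1$, because $N$ electrons lie within $0.8R$ of the origin. The attraction of $Y'$ by the first nucleus is $\cO(1/R)$, and so is the attraction of the other electrons by the second nucleus. If $|Y|$ or $|Y'|$ is less than $N-1$, the energy is at least $E_{N-1}+E_{N-2}-C/t$. Otherwise the remaining electron is at distance $t$ from the origin, and we conclude as in i).
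\end{proof}

\subsection{Weighted estimates}

Let $\gamma>0$ be the distance from $E_{N-1}$ to the rest of the spectrum of $h_{N-1}$. Fix $t_0\geq1$ so large that $(\nu+2)/t_0\leq\kappa/2$ and $(\kappa+1/t_0)^2\leq\kappa^2+\gamma$. For $\epsilon\in(0,\frac12)$ we put
$$
\la t\ra:=t_0+t,\qquad w(t):=e^{\kappa t}\la t\ra^{-\nu-\frac12-\epsilon},
$$
so that $\kappa/2\leq(\log w)'\leq\kappa$. We write an atomic configuration as $(y,x)$ with $x=x_N$, and we set $r:=|x|$, $\omega:=x/r$ and $\la y\ra:=t_0+|y|$.

\begin{proposition}\label{P:decay}
Let $\Phi\in\cG_N$ and $b:=(E_{N-2}-E_{N-1})^{1/2}$. For every $\epsilon\in(0,\frac12)$,
\begin{align}
w(t)e^{b\tau}\big(|\Phi|+|\nabla\Phi|\big)&\in L^2,\label{E:d1}\\
w(r)\la y\ra^2\big(|\Phi|+|\nabla\Phi|\big)&\in L^2.\label{E:d2}
\end{align}
\end{proposition}

\begin{proof}
Let $F=F(t)$ vanish at $0$, with $F'=\kappa-(\nu+\epsilon)/t$ on $(L,T)$ and $F'=0$ elsewhere. Since $\kappa\nu=Q$, we have for large $L$
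\begin{equation}\label{E:margin}
\frac{\kappa^2}2-\frac{Q+\kappa\epsilon/4}t-\frac12\Big(\kappa-\frac{\nu+\epsilon}t\Big)^2\geq\frac{\kappa\epsilon}{2t},\qquad t\geq L .
\end{equation}
Localize with $\chi(t/L)$ and $\tilde\chi(t/L)$, and apply Lemma \ref{L:ext} i) with $\kappa\epsilon/4$ in place of $\epsilon$. For all $v\in\cH_N\cap H^1$ we get
$$
\big\la v,(h_N-E_N-\tfrac12F'^2)v\big\ra\geq c\|\la t\ra^{-1/2}v\|^2-C\|v\|_{L^2(t\leq2L)}^2,
$$
uniformly in $T$. For $v=e^F\Phi$ the left side vanishes by \eqref{E:agmon}. Letting $T\to\infty$, we find $w(t)\Phi\in L^2$.

Now take $F=\min(\log w(t)+b\tau,T)$, so that $|\nabla F|^2\leq\kappa^2+b^2$. Note that $E_{N-2}-E_N=\kappa^2/2+b^2$. By Lemma \ref{L:ext} ii), the form $h_N-E_N-\frac12|\nabla F|^2$ is at least $b^2/4$ on functions supported in $\{\tau\geq L\}$, for large $L$. Localizing in $\tau$ and using \eqref{E:agmon}, we obtain
$$
\|e^F\Phi\|\leq C\|e^F\Phi\|_{L^2(\tau\leq2L)}\leq C\|w(t)\Phi\| .
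$$
With \eqref{E:grad} this proves \eqref{E:d1}.

To get \eqref{E:d2} we check that $w(r)\la y\ra^2\leq Cw(t)e^{b\tau}$. If $r=t$, this is clear, as $|y|\leq N\tau$. Otherwise $r\leq\tau$, so $w(r)\leq w(t)e^{-\kappa(t-\tau)/2}$, while $\la y\ra\leq C\la\tau\ra\la t-\tau\ra$.
\end{proof}

We also use the standard fact \cite{Ag} that the elements of $\cG_{N-1}$ and their gradients decay exponentially in the $L^2$ sense.

\subsection{Asymptotic expansion of the Dyson orbitals}\label{SS:dyson}

The eigenvalue equation reads
\begin{equation}\label{E:split}
\big(h_{N-1}-\tfrac12\Delta_x-E_N\big)\Phi=-V\Phi,\qquad V:=-\frac Zr+\sum_{i<N}\frac1{|x-x_i|}.
\end{equation}
We have the pointwise bounds
$$
\la r\ra|V|\leq C\Big(1+\frac1r+\sum_{i<N}\frac{\la y\ra}{|x-x_i|}\Big),\qquad
r^2\Big|V+\frac Qr\Big|\leq\sum_{i<N}\Big(|x_i|+\frac{|x_i|^2}{|x-x_i|}\Big).
$$
Hence, by \eqref{E:d2} and Hardy's inequality,
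\begin{equation}\label{E:V}
\la r\ra w(r)V\Phi\in L^2,\qquad r^2w(r)(V+Q/r)\Phi\in L^2 .
\end{equation}

Consider first $\Phi^\perp:=(1-P)\Phi$. The operator on the left of \eqref{E:split} commutes with $P$, and it is at least $\kappa^2/2+\gamma$ on $\Ran(1-P)$. Apply \eqref{E:agmon} with $F=\min(\log(\la r\ra w(r)),T)$. This weight commutes with $P$ and satisfies $|\nabla F|^2\leq\kappa^2+\gamma$. We get $\frac\gamma2\|e^F\Phi^\perp\|\leq\|e^FV\Phi\|$. So \eqref{E:V} and \eqref{E:grad} give
\begin{equation}\label{E:perp}
\la r\ra w(r)\big(|\Phi^\perp|+|\nabla\Phi^\perp|\big)\in L^2 .
\end{equation}

Next we apply $P$ to \eqref{E:split} and find
$$
\Big(-\frac12\Delta+\frac{\kappa^2}2-\frac Qr\Big)d_\Phi=-\sqrt N\,P\Big(V+\frac Qr\Big)\Phi .
$$
As $\Phi$ runs over $\cG_N$, the components of $d_\Phi$ span a finite-dimensional rotation invariant subspace of $L^2(\R^3)$. They therefore contain only finitely many spherical harmonics. Let $\phi(r)/r$ be the coefficient of one of these, of degree $\ell$, in one component. Then
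$$
\phi''=\Big(\kappa^2-\frac{2Q}r+\frac{\ell(\ell+1)}{r^2}\Big)\phi+\varrho,\qquad w\phi,\ r^2w\varrho\in L^2(1,\infty).
$$
The function $\phi_0(r):=r^\nu e^{-\kappa r}$ solves the same equation with $\varrho=0$ and with $\nu(\nu-1)$ in place of $\ell(\ell+1)$. Writing $\phi=\alpha\phi_0$, we obtain
$$
(\phi_0^2\alpha')'=\phi_0^2\beta,\qquad r^{\frac32-\epsilon}\beta\in L^2(1,\infty).
$$
The second solution $\phi_0\int_1^r\phi_0^{-2}$ of the homogeneous equation grows exponentially, so it cannot be present in $\phi$. Hence
$$
\alpha'(r)=-\int_r^\infty\frac{\phi_0(u)^2}{\phi_0(r)^2}\,\beta(u)\rd u .
$$
The kernel is at most $Ce^{-\kappa(u-r)}$. Thus $r^{3/2-\epsilon}\alpha'$ is in $L^2\cap L^\infty$ on $(1,\infty)$. By the Cauchy--Schwarz inequality, $\alpha$ has a limit $\alpha_\infty$ and
\begin{equation}\label{E:alpha}
|\alpha(r)-\alpha_\infty|+|\alpha'(r)|\leq Cr^{-1+\epsilon}.
\end{equation}
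Summing over the harmonics and the components proves Theorem \ref{T:dyson}. We record the form in which the result will be used.

\begin{proposition}\label{P:tail}
Put $\Phi^\infty(y,x):=r^{\nu-1}e^{-\kappa r}(a(\omega)\Phi)(y)$. For every $\epsilon\in(0,\frac12)$ and $i\leq N$,
\begin{gather}
\la r\ra w(r)\big(|\sqrt N\Phi-\Phi^\infty|+|\nabla(\sqrt N\Phi-\Phi^\infty)|\big)\in L^2(r\geq1),\label{E:t1}\\
w(t)\,|x_i|\Big(\nabla_i+\kappa\frac{x_i}{|x_i|}\Big)\Phi\in L^2 .\label{E:t2}
\end{gather}
\end{proposition}

\begin{proof}
The first claim follows from \eqref{E:perp}, and from \eqref{E:alpha} with $\epsilon/2$ in place of $\epsilon$. In the second we may take $i=N$, by antisymmetry. Where $r\leq\max(\tau,1)$ we use \eqref{E:d1}. Elsewhere $r=t\geq1$. There we use \eqref{E:t1}, and the fact that $(\nabla_x+\kappa\omega)\Phi^\infty$ is $\cO(r^{\nu-2}e^{-\kappa r})$ in $L^2(\mathrm dy)$.
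\end{proof}

\begin{remark}\label{R:unif}
The proof of \eqref{E:alpha} is unchanged if the repulsion is multiplied by $\lambda\in[0,1]$ and $Q$ is replaced by $Z-\lambda(N-1)>0$. For $\|\Phi\|=1$, its constants depend only on $N$, $Z$, $\epsilon$, $\ell$ and on lower bounds for $\kappa$, $b$ and $\gamma$.
\end{remark}

\section{Asymptotics of the one-well eigenfunctions}\label{S:well}

From now on we assume \eqref{H}, we fix $\epsilon\in(0,\frac12)$, and $R$ is large. We close the second well, build quasi-modes for the resulting operator, and show that they describe its eigenfunctions in the middle of the barrier.

\subsection{The one-well operator}

Choose $\Lambda>0$, independent of $R$, such that $H+\Lambda\geq E_\infty+1$. We put
$$
H_1:=H+\Lambda\,\mathbf 1_{\{t>0.7R\}},\qquad w_R:=w(\bar t\,),\qquad\bar t:=\min(t,0.6R).
$$
This operator commutes with $\sG$.

\begin{lemma}\label{L:count}
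There is $c_0>0$ such that, for large $R$, the spectral projections $\Pi_1$ of $H_1$ and $\Pi$ of $H$ on $(-\infty,E_\infty+c_0)$ have ranks at most $\dim\cG$ and $2\dim\cG$.
\end{lemma}

\begin{proof}
Give each electron the factor $\chi(20|x_i|/R)$, or $\chi(20|x_i-Re|/R)$, or the product of the two corresponding $\tilde\chi$. A piece with $k$ and $l$ electrons at the two nuclei has energy at least $E_k+E_l-C/R$. By \eqref{H2}, this exceeds $E_\infty+c$ unless $\{k,l\}=\{N,N-1\}$. If $(k,l)=(N,N-1)$, the energy still exceeds $E_\infty+c$ when the piece is orthogonal to the copy of $\cG$ placed at the nuclei. By antisymmetry this amounts to $\dim\cG$ linear conditions in all. The same holds for $(k,l)=(N-1,N)$. On these last pieces $t\geq0.9R$, so no condition is needed for $H_1$. The min-max principle concludes.
\end{proof}

\begin{lemma}\label{L:res}
Let $\mu=E_\infty+\cO(1/R)$. For all $v\in\cH_n\cap H^2$,
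$$
\|w_Rv\|+\|w_R\nabla v\|\leq C\big(R\,\|w_R(H_1-\mu)v\|+\|v\|\big).
$$
\end{lemma}

\begin{proof}
Let $F=F(t)$ vanish at $0$, with $F'=\kappa-(\nu+\epsilon)/t-C_1/R$ on $(L,0.6R)$ and $F'=0$ elsewhere. Then $e^{2F}$ is comparable to $\la\bar t\,\ra w_R^2$, uniformly in $R$. For $L$ and $R$ large,
$$
\frac12F'^2\leq\frac12\Big(\kappa-\frac{\nu+\epsilon}t\Big)^2-\frac{\kappa C_1}{2R},\qquad t\geq L .
$$
Localize in the three regions $t\leq2L$, $L\leq t\leq0.8R$ and $t\geq0.7R$. In the second we use Lemma \ref{L:ext} iii) and \eqref{E:margin}, noting that $2E_{N-1}-E_\infty=\kappa^2/2$. We choose $C_1$ so as to absorb all the terms of order $1/R$. In the third region $F'=0$ and $H_1-\mu\geq\frac12$. The localization error is $\cO(R^{-2})$ outside the first region. Therefore, for $\psi\in\cH_n\cap H^1$,
$$
\big\la\psi,(H_1-\mu-\tfrac12F'^2)\psi\big\ra\geq c\|\la\bar t\,\ra^{-1/2}\psi\|^2-C\|\psi\|^2_{L^2(t\leq2L)} .
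$$
For $\psi=e^Fv$, identity \eqref{E:agmon} turns this into
$$
c\|w_Rv\|^2\leq CR\,\|w_Rv\|\,\|w_R(H_1-\mu)v\|+C\|v\|^2 .
$$
The bound on the gradient follows from \eqref{E:grad}.
\end{proof}

\subsection{Building quasi-modes for large $R$}

The ion attracts the outgoing electron with a force which is small, but acts over a distance of order $R$. As in the formal theory \cite{He,Sm}, we account for it by a factor $e^g$, where
$$
g(x):=\nu\int_0^{|x|}\Big(\frac1{|u\omega-Re|}-\frac1R\Big)\rd u,\qquad\omega=\frac x{|x|},\quad|x|\leq0.7R .
$$
This is a fixed function of $z=x/R$, of the form $|z|g_0(z)$ with $g_0$ smooth and $g_0(0)=0$. Hence
\begin{equation}\label{E:g}
|g|\leq\frac{C|x|^2}{R^2},\quad|\nabla g|\leq\frac{C|x|}{R^2},\quad|\nabla^2g|\leq\frac C{R^2},\quad\kappa\,\omega\cdot\nabla g=\frac Q{|x-Re|}-\frac QR .
\end{equation}

We write a molecular configuration as $(y,x,y')$, with $y=(x_1,\dots,x_{N-1})$, $x=x_N$ and $y'=(x_{N+1},\dots,x_n)$. The notation $Re-y'$ means that each position in $y'$ is inverted, the spins being kept. Let $\zeta$ be a smooth cut-off function equal to $1$ on $[0,0.65]$ and to $0$ on $[0.7,\infty)$. Put
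$$
G:=\sum_{i\leq N}g(x_i),\qquad\chi_1(y):=\prod_{i<N}\chi\Big(\frac{20|x_i|}R\Big),\qquad\chi_2(y'):=\chi_1(Re-y').
$$
For $\xi\in\cG$ we define
$$
\tilde f_\xi(y,x,y'):=\prod_{i\leq N}\zeta\Big(\frac{|x_i|}R\Big)\,\chi_2(y')\,e^G\,\xi(y,x;Re-y').
$$
This function is antisymmetric in the first $N$ variables and in the last $N-1$. Its $\binom nN$ permuted copies have disjoint supports. The quasi-mode $f_\xi\in\cH_n\cap H^2$ is their signed sum, divided by $\binom nN^{1/2}$. Norms with symmetric weights are thus the same for $f_\xi$ and for $\tilde f_\xi$. On the support of $\tilde f_\xi$ we have $t=\max_{i\leq N}|x_i|\leq0.7R$, so $H_1f_\xi=Hf_\xi$. The map $\xi\mapsto f_\xi$ is linear and commutes with $\sG$.

\begin{lemma}\label{L:qm}
Put $E(R):=E_\infty+Q(Q-1)/R$. For $\|\xi\|=1$,
$$
\|f_\xi\|=1+\cO(R^{-2}),\qquad\|w_Rf_\xi\|\leq C,\qquad\|w_R(H_1-E(R))f_\xi\|\leq CR^{-2}.
$$
\end{lemma}

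\begin{proof}
The first two claims follow from \eqref{E:d1}, \eqref{E:g} and the decay of $\cG_{N-1}$. For the third, write $H$ as the sum of $h_N$, of $h_{N-1}$ centered at $Re$, and of
$$
W:=\frac{Z^2}R-\sum_{i\leq N}\frac Z{|x_i-Re|}-\sum_{j>N}\frac Z{|x_j|}+\sum_{i\leq N<j}\frac1{|x_i-x_j|}.
$$
On the support of $\tilde f_\xi$ all these distances are at least $R/5$. Replacing $x_j$ by $Re$ for $j>N$ and using \eqref{E:g}, we get
$$
W=\frac{Q(Q-1)}R-\kappa\sum_{i\leq N}\frac{x_i}{|x_i|}\cdot\nabla g(x_i)+\cO\Big(\frac{|Re-y'|}{R^2}\Big).
$$
So, on this support, and with $\xi$ evaluated at $(y,x;Re-y')$,
$$
(H-E(R))(e^G\xi)=-e^G\sum_{i\leq N}\nabla g(x_i)\cdot\Big(\nabla_i+\kappa\frac{x_i}{|x_i|}\Big)\xi+\cO\Big(\frac{1+|Re-y'|}{R^2}\Big)\xi .
$$
By \eqref{E:g}, \eqref{E:t2} and \eqref{E:d1}, the right side multiplied by $w(t)$ has norm $\cO(R^{-2})$.

There remain the commutators with the cut-off functions. The one with $\chi_2$ is $\cO(e^{-cR})$ in the same norm, by the decay of $\cG_{N-1}$. The one with $\zeta$ is bounded in this norm and is supported in $\{t\geq0.65R\}$, where $w_R\leq e^{-cR}w(t)$.
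\end{proof}

\subsection{$H^1$-estimate of the eigenfunctions}

Lemma \ref{L:qm} and the spectral theorem give $\|(1-\Pi_1)f_\xi\|\leq CR^{-2}\|\xi\|$. So $\xi\mapsto\Pi_1f_\xi$ is isometric up to $\cO(R^{-2})$. By Lemma \ref{L:count} it is a bijection from $\cG$ onto $\Ran\Pi_1$, and it commutes with $\sG$.

Let $u=\Pi_1f_\xi$ be a normalized eigenfunction of $H_1$, with eigenvalue $\mu$. Then
\begin{equation}\label{E:mu}
|\mu-E(R)|=\|\Pi_1(H_1-E(R))f_\xi\|\leq CR^{-2}.
\end{equation}
We apply Lemma \ref{L:res} to $u$ and to $u-f_\xi$. Since $(H_1-\mu)(u-f_\xi)=-(H_1-\mu)f_\xi$, we find
\begin{align}
\|w_Ru\|+\|w_R\nabla u\|&\leq C,\label{E:u}\\
\|w_R(u-f_\xi)\|+\|w_R\nabla(u-f_\xi)\|&\leq C/R .\label{E:uf}
\end{align}

In the shell $\cS:=\{0.45R\leq t\leq0.6R\}$ we can replace $f_\xi$ by an explicit function. Put
$$
\Omega:=\Big\{|x_i|\leq\tfrac R{10}\ (i<N),\quad 0.45R\leq|x|\leq0.6R,\quad|x_j-Re|\leq\tfrac R{10}\ (j>N)\Big\}.
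$$
This subset of $\cS$ has $M:=N\binom nN$ disjoint permuted copies. Let $p_\xi$ be the antisymmetric function on $\cS$ which vanishes off these copies and is given on $\Omega$ by
\begin{equation}\label{E:p}
p_\xi:=M^{-1/2}\chi_1(y)\chi_2(y')\,e^{g(x)}\,\xi^\infty,\qquad
\xi^\infty:=r^{\nu-1}e^{-\kappa r}\big(\cA(\omega)\xi\big)(y;Re-y').
\end{equation}

\begin{proposition}\label{P:H1}
With $u$ and $\xi$ as above, $v:=u-p_\xi$ satisfies
$$
\big\|e^{\kappa t}(|v|+|\nabla v|)\big\|_{L^2(\cS)}\leq CR^{\nu-\frac12+\epsilon}.
$$
\end{proposition}

\begin{proof}
On $\cS$ the weight $w_R$ is comparable to $e^{\kappa t}R^{-\nu-1/2-\epsilon}$. In view of \eqref{E:uf}, it is enough to show that $f_\xi-p_\xi$ and its gradient, multiplied by $w(t)$, are $\cO(1/R)$ in $L^2(\cS)$. By antisymmetry we may restrict to the set where $|x|=t$ and $y'$ lies in the support of $\chi_2$.

The part where $\tau\geq R/20$ contributes $\cO(e^{-cR})$, by \eqref{E:d1} for $f_\xi$ and by the decay of $\cG_{N-1}$ for $p_\xi$. On the rest, $\chi_1$ and all the factors $\zeta$ are equal to one, so that
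$$
M^{1/2}(f_\xi-p_\xi)=\chi_2\Big(e^G\big(\sqrt N\xi-\xi^\infty\big)+\big(e^G-e^{g(x)}\big)\xi^\infty\Big).
$$
The first term contributes $\cO(1/R)$ by \eqref{E:t1}, since $r\geq0.45R$. The second contributes $\cO(R^{-2})$, because $e^G-e^{g(x)}$ and its gradient are $\cO(\la y\ra^2R^{-2})$.
\end{proof}

\section{Asymptotics of the splitting}\label{S:split}

We first express the splitting through an interaction term, with a quadratic error. We then write this term as a Wronskian and compute it.

A prime denotes the image of a function under $\cI$. In particular $t'$ is the $N$-th smallest of the $|x_i-Re|$. Two sets of $N$ electrons among $2N-1$ have a common element, whence
\begin{equation}\label{E:tt}
t+t'\geq R .
\end{equation}
We put $\delta_R:=1/w(0.6R)$. Note that $\delta_R^2=\cO(e^{-1.1\kappa R})$.

\subsection{Energy estimation}

Fix $\Gamma$. Let $u_k=\Pi_1f_{\xi_k}$, $1\leq k\leq m$, be an orthonormal basis of $\Ran\Pi_1\cap\cH^\Gamma$ made of eigenfunctions of $H_1$, with eigenvalues $\mu_k$. The $\xi_k$ form a basis of $\cG^\Gamma$, which is orthonormal up to $\cO(R^{-2})$. The residuals are
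$$
\rho_k:=(H-\mu_k)u_k=-\Lambda\,\mathbf 1_{\{t>0.7R\}}u_k .
$$
By \eqref{E:tt} we have $w_Rw_R'\geq c/\delta_R$. So \eqref{E:u} gives
\begin{equation}\label{E:small}
\|\rho_k\|=\cO(\delta_R),\qquad\la u_j',u_k\ra=\cO(\delta_R),\qquad\la u_j,\rho_k\ra=\cO(\delta_R^2).
\end{equation}
The next lemma plays the role of the Kato--Temple inequality in \cite{HPS}. It is a trace version of the interaction matrix argument of \cite{HS}.

\begin{lemma}\label{L:trace}
The space $\Ran\Pi\cap\cH^{\Gamma,\pm}$ has dimension $m$. The eigenvalues of $H$ in it are $E(R)+\cO(R^{-2})$, and
$$
\sum_k\lambda_k^\pm=\sum_k\mu_k\pm\sum_k\la u_k',\rho_k\ra+\cO(\delta_R^2).
$$
\end{lemma}

\begin{proof}
Put $u_k^\pm:=(u_k\pm u_k')/\sqrt2$. By \eqref{E:small}, $(H-\mu_k)u_k^\pm$ is $\cO(\delta_R)$, and hence so is $(1-\Pi)u_k^\pm$. The vectors $\Pi u_k^\pm$ thus have a Gram matrix $\mathsf S=1+\cO(\delta_R)$. As $\Gamma$ and the sign vary, we obtain $2\dim\cG$ independent vectors. By Lemma \ref{L:count} they span $\Ran\Pi$, which proves the first claim.

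In the basis $(\Pi u_k^\pm)_k$, the matrix of $H$ is $\operatorname{diag}(\mu_k)+\mathsf S^{-1}\mathsf B$, where
\begin{align*}
\mathsf B_{jk}&:=\la\Pi u_j^\pm,(H-\mu_k)u_k^\pm\ra=\la u_j^\pm,(H-\mu_k)u_k^\pm\ra+\cO(\delta_R^2)\\
&\phantom{:}=\pm\la u_j',\rho_k\ra+\cO(\delta_R^2).
\end{align*}
As $\mathsf B=\cO(\delta_R)$, the second claim follows from \eqref{E:mu}. The third is obtained by taking the trace.
\end{proof}

\subsection{Wronskian formula}

We drop the index $k$. Let $\theta_0$ be smooth and non-decreasing, equal to $0$ on $(-\infty,-\frac1{10}]$ and to $1$ on $[\frac1{10},\infty)$. The function $\theta:=\theta_0((t-t')/R)$ is symmetric and Lipschitz, with $|\nabla\theta|\leq C/R$. Define, with a sum over the spins,
$$
\cW:=\frac12\int\nabla\theta\cdot\big(\overline{u'}\,\nabla u-u\,\nabla\overline{u'}\big).
$$
We test the equation $(H-\mu)u=\rho$ against $\theta u'$, and the equation $(H-\mu)u'=\rho'$ against $\theta u$. Subtracting, we get $\cW=\la\theta u',\rho\ra-\la\rho',\theta u\ra$. On the supports of $(1-\theta)\rho$ and of $\theta\rho'$, both $t$ and $t'$ are at least $0.6R$. Therefore, by \eqref{E:u},
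\begin{equation}\label{E:W}
\la u',\rho\ra=\cW+\cO(\delta_R^2).
\end{equation}

On the support of $\nabla\theta$ we have $|t-t'|\leq R/10$, hence $t,t'\geq0.45R$ by \eqref{E:tt}. Put
$$
\cL:=\{|t-t'|\leq R/10,\ t\leq0.6R,\ t'\leq0.6R\}.
$$
On the rest of this support, one of $t,t'$ exceeds $0.6R$ and the other exceeds $0.5R$. By \eqref{E:u}, that part contributes $\cO(e^{-1.05\kappa R})$ to $\cW$.

On $\cL$, Proposition \ref{P:H1} applies to both $u=p+v$ and $u'=p'+v'$, where $p=p_\xi$. By \eqref{E:tt}, the terms of $\cW$ containing both $v$ and $v'$ are
$$
\cO\big(R^{-1}R^{2\nu-1+2\epsilon}e^{-\kappa R}\big).
$$
Now put $r':=|x-Re|$. On $\Omega\cap\cL$ we have $t=r$ and $t'=r'$. We use the coordinates
\begin{equation}\label{E:prolate}
r+r'=R+\sigma,\qquad r-r'=Rz,\qquad\mathrm dx=\tfrac12rr'\rd\sigma\rd z\rd\varphi,
\end{equation}
where $\sigma\geq0$ and $\varphi$ is the angle around the axis. From \eqref{E:p} we get
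$$
\big\|e^{-\kappa t'}(|p|+|\nabla p|)\big\|_{L^2(\cL)}^2\leq CR^{2\nu-2}\int_{r,r'\leq0.6R}e^{-2\kappa(r+r')}\rd x\leq CR^{2\nu}e^{-2\kappa R}.
$$
So the terms containing $p$ and $v'$ are $\cO(R^{-1}R^\nu R^{\nu-1/2+\epsilon}e^{-\kappa R})$, and the same holds for $p'$ and $v$. Altogether,
\begin{equation}\label{E:Wp}
\cW=\frac12\int_\cL\nabla\theta\cdot\big(\overline{p'}\,\nabla p-p\,\nabla\overline{p'}\big)+\cO\big(R^{-\frac12+\epsilon}\cT(R)\big).
\end{equation}

\subsection{Proof of Theorem \ref{T:main}}

The integral in \eqref{E:Wp} is $M$ times the integral over $\Omega\cap\cL$. On this set $x$ runs over
$$
D:=\{|r-r'|\leq R/10,\ r\leq0.6R,\ r'\leq0.6R\}.
$$
Put $\omega':=(Re-x)/r'$. To evaluate $p'$ on $\Omega\cap\cL$, we invert all the positions and then exchange $y$ with $y'$, which takes $N-1$ transpositions. This gives
$$
p'=(-1)^{N-1}M^{-1/2}\chi_1\chi_2\,e^{g(Re-x)}(r')^{\nu-1}e^{-\kappa r'}\big(\sX\cA(\omega')\xi\big)(y;Re-y').
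$$
Only the variable $x$ appears in $\nabla\theta$, and $\nabla_x\theta=R^{-1}\theta_0'(z)(\omega+\omega')$. The operator $\nabla_x$ multiplies $e^{-\kappa r}$ by $-\kappa\omega$, and $e^{-\kappa r'}$ by $\kappa\omega'$. When it falls on any other factor, we gain a factor $1/R$. We integrate over $y$ and $y'$, where removing $\chi_1\chi_2$ costs $\cO(e^{-cR})$. The integral term of \eqref{E:Wp} becomes
\begin{equation}\label{E:last}
-\frac{\kappa}{2}\,R^{2\nu-1}\int_D\theta_0'(z)\big(B(x)+\cO(R^{-1})\big)\frac{e^{-\kappa(r+r')}}{rr'}\rd x,
\end{equation}
where
$$
B(x):=(-1)^{N-1}|\omega+\omega'|^2\,e^{g(x)+g(Re-x)}\Big(\frac{rr'}{R^2}\Big)^\nu\big\la\sX\cA(\omega')\xi,\cA(\omega)\xi\big\ra .
$$
On the segment between the nuclei we have $\omega=\omega'=e$, and
$$
g(x)=\nu\Big(\log\frac R{r'}-\frac rR\Big),\qquad g(Re-x)=\nu\Big(\log\frac Rr-\frac{r'}R\Big).
$$
So $B$ is equal to the constant $4e^{-\nu}\la\xi,K\xi\ra$ there. Moreover $B$ is a smooth function of $x/R$ on the lens $\{r,r'\leq0.6R\}$, with bounds independent of $R$. A point of $D$ lies at distance $\cO(\sqrt{\sigma R})$ from the segment. Hence
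$$
B(x)=4e^{-\nu}\la\xi,K\xi\ra+\cO\big(\sqrt{\sigma/R}\,\big).
$$
The set $D$ contains $\{0\leq\sigma\leq R/10,\ |z|\leq1/10\}$, and $\int\theta_0'=1$. Using \eqref{E:prolate}, we see that \eqref{E:last} equals
$$
-\frac\kappa2R^{2\nu-1}e^{-\kappa R}\cdot\frac\pi\kappa\,\Big(4e^{-\nu}\la\xi,K\xi\ra+\cO(R^{-1/2})\Big).
$$
With \eqref{E:W} and \eqref{E:Wp}, this yields
$$
\la u_k',\rho_k\ra=-2\pi\,\cT(R)\big(\la\xi_k,K\xi_k\ra+\cO(R^{-\frac12+\epsilon})\big).
$$
Finally $\sum_k\la\xi_k,K\xi_k\ra=\tr(K|_{\cG^\Gamma})+\cO(R^{-2})$. Theorem \ref{T:main} now follows from Lemma \ref{L:trace}. \qed

\subsection{Relation to the half-line oscillator}

The operator studied in \cite{HPS} is the odd part of the double well $-\partial_x^2+(|x|-k)^2$. Its quasi-mode is a Hermite function plus a small multiple of the growing solution of the same equation, and the energy shift is a boundary term at $x=0$. In our setting the Hermite function is replaced by $u$, and the growing solution by the mirror image $u'$. The boundary term is $\cW$. We spread it over a layer of width comparable to $R$, so that the $H^1$-estimate of Proposition \ref{P:H1} is enough and no pointwise bound on a many-electron function is needed.

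\section{Atoms with $S$ states}\label{S:spin}

\subsection{The spin factor and proof of Theorem \ref{T:spin}}

For $S$ states the group $O(2)$ acts on $\cG$ by scalars, and each total spin $S$ listed in the theorem occurs exactly once. By Remark \ref{R:irred}, we only have to compute $\la\xi,K\xi\ra$ for a unit vector $\xi$ of spin $S$.

The Dyson orbitals are radial, and $a$ commutes with the spin rotations. By Schur's lemma, $a$ is $A/\sqrt{4\pi}$ times an isometry onto the subspace of spin $s\pm\frac12$ of $\cG_{N-1}\otimes\C^2$. So $\cA(e)\xi=A\psi/\sqrt{4\pi}$, where $\psi$ is a unit vector of total spin $S$.

Let $\mathbf S_1,\mathbf S_2$ be the spins of the two ions and $\boldsymbol\sigma$ the Pauli matrices of the electron. Put $T_j:=\boldsymbol\sigma\cdot\mathbf S_j+\frac12$ and $T:=T_1+T_2$. Then
$$
T_1^2=T_2^2=(s+\tfrac12)^2,\qquad T_1\psi=\pm(s+\tfrac12)\psi .
$$
In the subspace of total spin $S$, the spin $S_0$ of the pair of ions is $S-\frac12$ or $S+\frac12$. In these two cases $T$ equals $S+\frac12$ and $-(S+\frac12)$ respectively, while $\sX=(-1)^{2s-S_0}$. On that subspace, therefore,
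$$
\sX=(-1)^{2s-S+\frac12}\,\frac T{S+\frac12}.
$$
The identity $(T-T_1)^2=T_1^2$ reads $T^2=TT_1+T_1T$. Its expectation in $\psi$ gives $(S+\frac12)^2=\pm(2s+1)\la\psi,T\psi\ra$. Since $N-1$ and $2s$ have the same parity, we conclude that
$$
4\pi\la\xi,K\xi\ra=\pm(-1)^{S-\frac12}\,\frac{S+\frac12}{2s+1}\,A^2 .
$$
This proves \eqref{E:spin}. \qed

\subsection{Proof of Theorem \ref{T:examples}}

\paragraph{Two electrons}
We have $E_1=-Z^2/2$. The trial state $1s^2$ gives $E_2\leq-Z^2+5Z/8$. Dropping the repulsion and using the Pauli principle gives $E_3\geq-9Z^2/8$. So \eqref{H} holds for $Z>5/3$.

The ion has the spatial ground state $\vartheta(y)=(Z^3/\pi)^{1/2}e^{-Z|y|}$ and spin $s=\frac12$. The ground state of the atom is a spin singlet times a positive, rotation invariant function $\psi(y,x)$. We thus have $S$ states, with the lower sign in \eqref{E:spin}. It remains to show that $A>0$, that is,
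\begin{equation}\label{E:lower}
\int\vartheta(y)\psi(y,x)\rd y\geq c\,r^{\nu-1}e^{-\kappa r}\quad\text{for large } r.
\end{equation}
This is essentially the lower bound of \cite{AHHM}, and we do not claim it as new. Here is a short proof.

On every ball of radius $2$, Harnack's inequality gives $\sup\psi\leq C\inf\psi$ \cite{AiSi}. On the concentric unit ball, $\sup|\nabla\psi|$ is at most $C$ times this supremum \cite{HHS}. Both constants are independent of the center. So $\log\psi$ is globally Lipschitz, and the same is true of
$$
U(x):=\int\vartheta^2\log(\psi/\vartheta)\rd y .
$$
In the sense of distributions,
$$
-\frac12\Delta\log\psi-\frac12|\nabla\log\psi|^2-\frac Z{|y|}-\frac Zr+\frac1{|x-y|}=E_2 .
$$
We integrate this against $\vartheta(y)^2$ and use three inequalities:
\begin{gather*}
\vartheta\nabla\vartheta\cdot\nabla_y\log\psi-\tfrac12\vartheta^2|\nabla_y\log\psi|^2\leq\tfrac12|\nabla\vartheta|^2,\\
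\int\vartheta^2|\nabla_x\log\psi|^2\rd y\geq|\nabla U|^2,\qquad\int\frac{\vartheta^2}{|x-y|}\rd y\leq\frac1r .
\end{gather*}
The result is $E_2\leq E_1-\frac12\Delta U-\frac12|\nabla U|^2-Q/r$. In other words, $e^U$ is a positive supersolution of $-\frac12\Delta+\kappa^2/2-Q/r$. For a large constant $C$, the function $r^{\nu-1}e^{-\kappa r}(1+C/r)$ is a subsolution near infinity, and it tends to zero. The maximum principle yields $e^U\geq cr^{\nu-1}e^{-\kappa r}$ for large $r$. By Jensen's inequality $\int\vartheta\psi\rd y\geq e^U$, which proves \eqref{E:lower}.

\paragraph{Three electrons}
Scaling the lengths by $Z$ and the energies by $Z^2$, we obtain an atom with nuclear charge $1$ and with the repulsion multiplied by $\lambda=1/Z$. This changes $A$ by a positive factor only. As $\lambda\to0$, the scaled energies $E_1,\dots,E_5$ tend to
$$
-\tfrac12,\quad-1,\quad-\tfrac98,\quad-\tfrac54,\quad-\tfrac{11}8 .
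$$
So \eqref{H} holds for small $\lambda$. The space $\cG_2$ is the singlet described above, and it converges to $1s^2$. By \cite{FG}, for small $\lambda$ the space $\cG_3$ is a single multiplet of spin $\frac12$ and angular momentum zero, and it converges to the span of the two determinants $1s^22s$. We therefore have $S$ states.

The quantities $\kappa$, $b$ and $\gamma$ have positive limits, with $\kappa\to\frac12$ and $\nu\to2$. By Remark \ref{R:unif} and \eqref{E:alpha}, for normalized $\Phi$,
$$
\Big|\sqrt{4\pi}\,r^{1-\nu}e^{\kappa r}|d_\Phi(x)|-A\Big|\leq Cr^{-1/2},\qquad r\geq1,
$$
uniformly for small $\lambda$. As $\lambda\to0$, the function $|d_\Phi|$ converges in $L^2$ to the modulus of the $2s$ orbital $(32\pi)^{-1/2}(2-r)e^{-r/2}$. Average the last inequality over $r_0\leq r\leq r_0+1$, let $\lambda\to0$, and then let $r_0\to\infty$. We find that the scaled amplitude $A$ tends to $8^{-1/2}$. It is thus positive for large $Z$. \qed

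\end{document}
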